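\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{On the large-scale homology of nodal sets of monochromatic random waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which macroscopic cycles are carried by the nodal set of a monochromatic random wave on a compact $n$-manifold, the spectral window being larger than any power of the logarithm of the frequency. The answer changes at dimension $n/2$. With probability tending to one, the nodal set contains a cycle following any prescribed framed sphere of dimension $j<n/2$, and it contains no cycle following a prescribed submanifold of dimension $j>n/2$. A theorem of Lefschetz type is a consequence.
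\end{abstract}

\maketitle

\section{Introduction}

Fix a compact connected Riemannian manifold $(M,g)$ without boundary, of dimension $n\ge 3$, and an orthonormal basis of real eigenfunctions, $\Delta\varphi_i+t_i^2\varphi_i=0$. The monochromatic random wave of frequency $T$ and window $\eta=\eta(T)$ is
\[
f=\sum_{T-\eta\le t_i\le T}c_i\,\varphi_i ,
\]
with independent standard Gaussian coefficients $c_i$. We assume that
\begin{equation}\label{E: window}
\eta\le T/2\qquad\text{and}\qquad \eta/(\log T)^A\to\infty\quad\text{for every }A.
\end{equation}
This includes the windows $\eta=T^\beta$ used in \cite{SW}. For large $T$ the nodal set $V(f)=f^{-1}(0)$ is almost surely a smooth hypersurface. An event holds \emph{with high probability} if its probability tends to $1$ as $T\to\infty$.

The topology of $V(f)$ at the scale of the wavelength $1/T$ is the subject of \cite{NS,SW,CS}. There are of the order of $T^n$ components, their diffeomorphism types obey a universal law, and Canzani and Sarnak showed that this law charges all of $H(n-1)$. Here $H(j)$ is the set of types of closed connected hypersurfaces of $\R^{j+1}$.

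These results do not describe how $V(f)$ sits in $M$ at scale $1$. For $n\ge3$ the experiments of Barnett and Jin show a giant component, and Sarnak conjectured that the nodal set percolates (see \cite[\S1.2]{BMW} and \cite[\S1.2]{DRRV}). In \cite{DRRV} an unbounded nodal component is constructed for positively correlated fields with fast decay, and in \cite{Ri} this is transferred to monochromatic waves in sufficiently high dimension. These are statements about paths. Giant cycles of higher dimension were introduced in \cite{BoSk}, and thresholds for them are obtained in \cite{DKS,SS} for Bernoulli and Voronoi models on flat tori. Those proofs use the symmetries of the torus, and do not control where the cycle lies. Our aim is to find the dimensions in which $V(f)$ contains cycles of prescribed macroscopic shape, on an arbitrary $M$.

Homology and cohomology have coefficients in $\Z/2$. Let $N\subset M$ be a closed connected submanifold of dimension $j$, with $1\le j\le n-1$, and let $U$ be a tubular neighbourhood of $N$, that is, the interior of an embedded closed normal disc bundle. We think of $U$ as very thin, but it does not depend on $T$. A set $\Sigma\subset M$ \emph{shadows $N$ in $U$} if $\Sigma\cap U$ contains a $j$-cycle homologous to $N$ in $U$.

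We call $N$ \emph{foldable} if, for some $m$, its normal bundle has $m$ pointwise independent sections and $N$ embeds in $\R^m$ with a nowhere vanishing normal field. There are two main examples.
\begin{itemize}
\item If $j<n/2$, every $N$ with trivial normal bundle whose type is in $H(j)$ is foldable. Take $m=j+1$.
\item If $j<n/4$, every $N$ is foldable. Take $m=2j+1$; a bundle of rank $n-j$ over $N$ has $n-2j$ independent sections.
\end{itemize}

\begin{theorem}\label{T: main}
Assume \eqref{E: window}, and fix $N$ and $U$.
\begin{enumerate}
\item If $j<n/2$ and $N$ is foldable, then with high probability $V(f)$ shadows $N$ in $U$.
\item If $j>n/2$, then with high probability $V(f)$ does not shadow $N$ in $U$.
\end{enumerate}
In the first case $\{f>0\}$ also shadows $N$, and in the second case not even $\{f\ge0\}$ does.
\end{theorem}

So while every type in $H(n-1)$ occurs at the scale of the wavelength, at scale $1$ the nodal set follows a given framed copy of a type in $H(j)$ when $j<n/2$, and does not when $j>n/2$. This gives a real and random analogue of the Lefschetz hyperplane theorem.

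\begin{corollary}\label{C: Lefschetz}
Let $1\le j<n/2$ and suppose that $H_j(M)$ is spanned by foldable submanifolds. Then with high probability
\[
H_j(V(f))\to H_j(M)\ \text{ is onto},\qquad H_{n-j}(V(f))\to H_{n-j}(M)\ \text{ is zero}.
\]
The hypothesis holds for every $M$ if $j<n/4$. It holds for every $j<n/2$ if $M$ is diffeomorphic to a torus or any other product of spheres. It holds for $j=1$ if $M$ is orientable or $n\ge4$.
\end{corollary}

\begin{corollary}\label{C: giant}
For every $\rho>0$, with high probability some connected component of $V(f)$ meets every ball of radius $\rho$ in $M$.
\end{corollary}

The window is only needed in the dimensions closest to $n/2$ when the covariance is known explicitly.

\begin{theorem}\label{T: sphere}
If $|2j-n|\ge2$, the conclusions of Theorem \ref{T: main} hold for random spherical harmonics of degree $T\to\infty$ on $S^n$. They also hold on $\R^n$ for $f(x)=f_0(Tx)$, where $f_0$ is the monochromatic field $H_{n,1}$ of \cite{CS}.
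\end{theorem}

For $n=3$, Theorem \ref{T: main} says that $V(f)$ follows any given orientation preserving loop and no given closed surface. Surfaces first appear for $n=5$, and from there on the result is not a statement about connectivity. We prove nothing about the middle dimension $j=n/2$; its planar case is the critical percolation problem of Bogomolny and Schmit \cite{BS,MRV}. We also leave open the non-foldable submanifolds with $n/4\le j<n/2$, and the volume and uniqueness of the component in Corollary \ref{C: giant}.

The proof has three steps. First, give $N\times N$ a metric which is symmetric in the two factors. The cup product shows that a symmetric random function on it has a positive cycle along the first factor with probability at least $1/2$. Second, we crumple $N\times N$ into the thin tube $U$ by Nash--Kuiper corrugations, almost preserving its metric. The crumpled sheet is flat at the scale of the wavelength, so the restriction of $f$ to it is close to a symmetric function. Third, since the bound $1/2$ tolerates no increase of the level, we must pay for the errors. We do so by pushing the sheet along its normal towards larger values of $f$, and showing that this is as good as adding a constant to $f$. Neither the FKG inequality nor a sharp threshold theorem is used.

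\section{Proof of Theorem \ref{T: main}}

Put $\Lambda=\log T$. A quantity is \emph{tame} if it is $O(\Lambda^A)$ for some $A$, and \emph{negligible} if it is $O(\Lambda^{-A})$ for every $A$. Constants $C,c>0$ do not depend on $T$. Unless we say otherwise, all metrics are multiplied by $T^2$, so that the wavelength is of order $1$. We write $|xy|$ for the distance from $x$ to $y$.

If the derivatives of order at most $l+n$ of a smooth centred Gaussian field have variance at most $s^2$, then
\begin{equation}\label{E: sup}
\text{its $C^l$ norm is at most $s\Lambda$ with high probability.}
\end{equation}
Indeed, by the Sobolev inequality the $p$-th moment of the $C^l$ norm on a unit ball is at most $(Cs\sqrt p)^p$. Take $p=\Lambda$ and sum over $O(T^n)$ balls. Likewise, $T^{O(1)}$ centred Gaussian variables of variance at most $s^2$ are all bounded by $s\Lambda$ with high probability.

We begin by smoothing the spectral window. Let $B(r)$ be the mean of $\cos(r\omega_1)$ over $\omega\in S^{n-1}$. Then $|B(r)|+|B'(r)|\le C(1+r)^{-(n-1)/2}$, and $r\mapsto B(\sqrt r)$ is Lipschitz. Put $w=\sqrt\eta$, so that $1/w$ is negligible.

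\begin{proposition}\label{P: covariance}
After multiplying $f$ by a positive constant, there are a smooth centred field $f^\flat$, jointly Gaussian with $f$, and a probability measure $\mu$ on $[1/4,2]$ with the following properties. The derivatives of any fixed order of $f^\flat$ have bounded variance, and those of $f-f^\flat$ have variance $O(1/w)$. The covariance $K$ of $f^\flat$ vanishes for $|xy|>2T/w$, and for $|xy|\le 4T/w$
\begin{equation}\label{E: K}
K(x,y)=\kappa(|xy|)+O\big(w^{-1}(1+|xy|)^{-(n-1)/2}\big),\qquad \kappa(r):=\int B(sr)\,d\mu(s).
\end{equation}
\end{proposition}

\begin{proof}
In this proof we use the original metric. Let $J=\{s: T-\eta\le|s|\le T\}$. Let $\psi$ be the convolution of $1_J$ with $w^{-1}\psi_0(\cdot/w)$, where $\psi_0$ is an even real Schwartz function of integral $1$ with $\widehat\psi_0$ supported in $[-1,1]$. Then $|\psi-1_J|(s)\le C_p(1+\dist(s,\partial J)/w)^{-p}$ for all $p$. Put
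\[
\Psi=\psi^2,\qquad \mathcal Z=(2\pi)^{-n}\int_{\R^n}\Psi(|\xi|)\,d\xi\asymp\eta T^{n-1},\qquad f^\flat=\mathcal Z^{-1/2}\sum_i\psi(t_i)c_i\varphi_i,
\]
and multiply $f$ by $\mathcal Z^{-1/2}$. The variance bounds follow by summing over unit intervals the estimate \cite{Ho,Xu}
\[
\sum_{s\le t_i\le s+1}|\nabla^l\varphi_i(x)|^2\le C_l(1+s)^{n-1+2l}.
\]

We have $\mathcal ZK=\Psi(\sqrt{-\Delta})=\frac1{2\pi}\int\widehat\Psi(t)\cos(t\sqrt{-\Delta})\,dt$, where $\widehat\Psi=O(\eta)$ is supported in $|t|\le2/w$. Finite propagation speed gives the support of $K$. The Hadamard parametrix \cite[\S3.1]{So} states that for small $|t|$ and $|xy|$, and $l_0$ large,
\[
\cos(t\sqrt{-\Delta})(x,y)=\sum_{l=0}^{l_0}\frac{u_l(x,y)}{(2\pi)^n}\int_{\R^n}e^{i\xi_1|xy|}\Big(\frac{\partial}{\partial|\xi|^2}\Big)^l\cos(t|\xi|)\,d\xi+O(1),
\]
with $u_l$ smooth and $u_0(x,x)=1$. Hence, with $\Psi_l=(\partial/\partial s^2)^l\Psi$,
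\[
\mathcal ZK(x,y)=\sum_{l=0}^{l_0}\frac{u_l(x,y)}{(2\pi)^n}\int_{\R^n}B(|\xi|\,|xy|)\,\Psi_l(|\xi|)\,d\xi+O(w).
\]
Since $w\le\sqrt T$, the range $|\xi|\notin[T/4,2T]$ contributes $O(T^{-p})$ for all $p$. In the remaining range $|\Psi_l(s)|\le C_p(Tw)^{-l}(1+\dist(s,J)/w)^{-p}$. Also $u_0=1+O(1/w)$ for $|xy|\le4/w$, and $w/\mathcal Z\asymp T^{1-n}/w$. This gives \eqref{E: K}, with $\mu$ proportional to $\Psi(Ts)s^{n-1}ds$ on $[1/4,2]$.
\end{proof}

Next we need one stage of the Nash--Kuiper construction \cite{Na,Ku}, with polynomial bounds and a curved target. We follow \cite[\S\S3--4]{CDS}. Here the metrics are not rescaled.

\begin{proposition}\label{P: fold}
Let $X$ be a closed manifold, $e_0:X\to U$ an embedding with a unit normal field, and $g_X$ a metric such that $g_X-e_0^*g$ is positive definite. For all small $\ep>0$ there is an embedding $e:X\to U$, with a unit normal field $\nu$, such that
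\begin{enumerate}
\item[(a)] $e$ is homotopic to $e_0$ in $U$, and its image lies in a fixed compact subset of $U$;
\item[(b)] $e^*g=g_X+O(\ep)$;
\item[(c)] for each $l$, the $C^l$ norms of $e$ and $\nu$ are at most $\ep^{-C_l}$;
\item[(d)] $|e(x)e(y)|\ge c\min(|xy|,1)$ for all $x,y\in X$, with $c$ independent of $\ep$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $M$ isometrically in a Euclidean space and let $\pi$ be the nearest point projection onto $M$. We prove (d) with the Euclidean distance on the left.

For small $|s|$ let $\gamma(s)=\sqrt2\,s+O(s^3)$ be the smooth solution of $J_0(\gamma(s))=(1+s^2)^{-1/2}$. Kuiper's corrugation $\Gamma=(\Gamma_1,\Gamma_2)$ is defined by $\Gamma(s,0)=0$ and
\[
\partial_t\Gamma(s,t)=\sqrt{1+s^2}\,\big(\cos(\gamma(s)\sin t),\,\sin(\gamma(s)\sin t)\big)-(1,0).
\]
It is $2\pi$-periodic in $t$, it vanishes for $s=0$, and $|\partial_t\Gamma|\le1/5$ for $|s|\le s_0$, say.

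By Nash's decomposition, $g_X-e_0^*g$ is a finite sum of terms $a^2d\phi^2$, where $a$ and $\phi$ are smooth and $d\phi\ne0$ on the support of $a$. Splitting each term into equal parts, we may assume that $|a\,d\phi|\le s_0/2$ in the metric $e_0^*g$. We add the terms one at a time. Suppose that $(e,\nu)$ satisfies (a), (c) and (d), and that $e^*g$ is $e_0^*g$ plus the previous terms, up to $O(\ep)$. Taking gradients and norms in $e^*g$, put
\[
\tau=\frac{de(\nabla\phi)}{|\nabla\phi|},\qquad s=a|\nabla\phi|,\qquad
e'=\pi\Big(e+\frac{\Gamma_1(s,\lambda\phi)\,\tau+\Gamma_2(s,\lambda\phi)\,\nu}{\lambda|\nabla\phi|}\Big),
\]
where $\lambda$ is a large power of $1/\ep$. Then $e'-e=O(1/\lambda)$ and
\[
de'(v)=de(v)+\frac{d\phi(v)}{|\nabla\phi|}\big(\partial_t\Gamma_1\,\tau+\partial_t\Gamma_2\,\nu\big)+O(\ep^{-C}\lambda^{-1}|v|).
\]
The component of $de(v)$ along $\tau$ is $d\phi(v)/|\nabla\phi|$, and $(1+\partial_t\Gamma_1)^2+(\partial_t\Gamma_2)^2=1+s^2$. Therefore $e'^*g=e^*g+a^2d\phi^2+O(\ep)$ and $|de'(v)-de(v)|\le|de(v)|/4$.

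By (c) there is a power $\rho$ of $\ep$, independent of $\lambda$, such that along any geodesic of $X$ of length at most $\rho$ the velocity of the image under $e$ stays within $|u|/5$ of its initial value $u$. The velocity of the image under $e'$ then stays within $|u|/2$ of $u$. This proves (d) for $e'$ when $|xy|\le\rho$. For $|xy|>\rho$ it follows from (d) for $e$, once $1/\lambda\ll\rho$. So $e'$ is an embedding.

Finally, $|\langle\nu,de'(v)\rangle|\le|de'(v)|/3$. Thus the projection of $\nu$ onto the normal space of $e'$ in $M$ has length at least $1/2$, and we normalize it to get $\nu'$. The pair $(e',\nu')$ satisfies (a) and (c). The number of steps does not depend on $\ep$, and the proposition follows.
\end{proof}

From now on $N$ is foldable, $d=2j\le n-1$, and $k$ is a fixed positive integer. Let $X$ be the disjoint union of $k$ copies of $N\times N$. The $m$ normal sections give an embedding $N\times B^m\to U$. Placing $k$ disjoint copies of $N$ in the ball $B^m$, we get an embedding $e_0:X\to U$ with a unit normal field. On each copy it is homotopic to the projection onto the first factor. Give both factors the same metric, so large that the product metric $g_X$ exceeds $e_0^*g$. Let $(e,\nu)$ be as in Proposition \ref{P: fold}, where $1/\ep$ is a power of $\Lambda$ to be chosen.

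We now rescale the metrics. The second derivative of $e$ and the derivative of $\nu$ become $O(\Lambda^C/T)$. The distance between different components of $X$ is $\infty$. Let $\{z_i\}$ be a maximal $\frac12$-separated subset of $X$, with Voronoi cells $Q_i$. These have diameter at most $1$ and volume $v_i\asymp1$. For a kernel $E$ on $X\times X$ put
\[
\|E\|_*^2=\sup_x\sum_i\,\sup_{y\in Q_i}|E(x,y)|^2 .
\]

Set
\[
\delta=\Lambda^{-4d-4},\qquad L=\delta^{-4}\Lambda^8,\qquad x^t=\exp_{e(x)}(t\nu(x))\quad(x\in X).
\]
Fix an even smooth probability density $\chi$ supported in $[-1,1]$, and define two fields on $X$:
\[
F_0(x)=f^\flat(x^0)-\int f^\flat(x^{Lu})\chi(u)\,du,\qquad F_1(x)=\frac{f^\flat(x^\delta)-f^\flat(x^{-\delta})}{2\delta}.
\]
Thus $F_a(x)=\int f^\flat(x^t)\,d\sigma_a(t)$, where $\sigma_0$ and $\sigma_1$ are signed measures on $[-L,L]$ of total mass zero and total variation $O(1/\delta)$. The first is even and the second is odd. By \eqref{E: K},
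\begin{equation}\label{E: filter}
\E\big(f^\flat(x^0)-F_0(x)\big)^2\le C\iint\frac{\chi(u)\chi(u')}{1+L|u-u'|}\,du\,du'\le CL^{-1/2}=C\delta^2\Lambda^{-4}.
\end{equation}
On a flat sheet in $\R^n$ the covariances of these fields would be
\[
\kappa_{ab}(\rho)=\iint\kappa\big(\sqrt{\rho^2+(t-u)^2}\big)\,d\sigma_a(t)\,d\sigma_b(u),\qquad\kappa_{ab}(\infty)=0 .
\]
By parity, $\kappa_{01}=\kappa_{10}=0$. The next proposition says that the folds are not seen.

\begin{proposition}\label{P: flat}
For every $A$, if $1/\ep$ is a large enough power of $\Lambda$, then
\[
\big\|\,\E F_a(x)F_b(y)-\kappa_{ab}(|xy|)\,\big\|_*=O(\Lambda^{-A})\qquad(a,b\in\{0,1\}).
\]
\end{proposition}

\begin{proof}
Let $D_0\ge L^2$ be a power of $\Lambda$, and put $\rho=|xy|$. We use normal coordinates on $M$ centred at $e(x)$, in which $x^t=t\nu(x)$. Below, $|t|,|u|\le L$ and $\iota$ denotes a negligible quantity.

Suppose $\rho\le D_0$ and write $y=\exp_xv$. Up to negligible errors, $x^t-y^u=(t-u)\nu(x)-de(v)$. Since $de(v)\perp\nu(x)$, part (b) of Proposition \ref{P: fold} gives
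\[
|x^ty^u|^2=\rho^2+(t-u)^2+O(\ep D_0^2)+\iota .
\]
By \eqref{E: K}, this range contributes $O(\delta^{-2}\ep D_0^{2+d/2})+\iota$ to the norm.

Suppose $\rho>D_0$. If $|e(x)e(y)|>3T/w$ then $\E F_a(x)F_b(y)=0$. Otherwise part (d) gives $\rho=O(T/w)$ and $|x^ty^u|\asymp\rho$. The image of the geodesic from $x$ to $y$ starts orthogonally to $\nu(x)$ and has acceleration $O(\Lambda^C/T)$. Hence $\langle e(y),\nu(x)\rangle=O(\Lambda^C\rho/w)$, and the chord $x^t-y^u$ has component $O(L+\iota\rho)$ along $\nu(x)$. The direction of the geodesic from $y^u$ to $x^t$ differs from that of the chord by $O(w^{-2})$. Therefore
\[
\big|\partial_t|x^ty^u|\big|\le CL/\rho+\iota .
\]
By \eqref{E: K}, $|K(x^t,y^u)-K(x^0,y^u)|\le(CL^2/\rho+\iota)\rho^{-(n-1)/2}$. Since $\sigma_a$ has total mass zero,
\begin{equation}\label{E: far}
|\E F_a(x)F_b(y)|\le C\delta^{-2}(L^2/\rho+\iota)\,\rho^{-(n-1)/2}.
\end{equation}
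The same bound holds for $\kappa_{ab}(\rho)$, for the same reason. There are $O(\rho^d)$ cells within distance $\rho$ of $x$, and $d\le n-1$. Summing over $O(\Lambda)$ dyadic ranges, we find that $\rho>D_0$ contributes $O(\delta^{-2}L^2/D_0)+\iota$ to the norm. It remains to choose $D_0$ and then $\ep$.
\end{proof}

\begin{remark}
Subtracting the average in $F_0$ removes the waves which graze the sheet. Without it the dyadic sum above would be of order $\Lambda$ when $d=n-1$. The window makes different pleats of the sheet independent.
\end{remark}

We now construct fields with nearly these covariances which depend only on the metric of $X$. Write $\kappa_{aa}(|x|)=(2\pi)^{-d}\int_{\R^d}S_a(\xi)e^{i\langle x,\xi\rangle}d\xi$. Projecting the sphere of radius $s$ gives
\[
S_a(\xi)=c_{n,d}\int s^{2-n}\int_{\R^{n-1-d}}\frac{|\widehat\sigma_a(\tau)|^2}{\tau}\,d\zeta\,d\mu(s),\qquad\tau=\big(s^2-|\xi|^2-|\zeta|^2\big)_+^{1/2},
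\]
where the integrand is $0$ if $\tau=0$, and there is no inner integral if $d=n-1$. Here $\widehat\sigma_0(\tau)=1-\widehat\chi(L\tau)$ and $|\widehat\sigma_1(\tau)|=|\sin\delta\tau|/\delta$. So $|\widehat\sigma_a(\tau)|^2/\tau$ is at least $c$ on $[1/8,2]$. It is Lipschitz on $[0,2]$, with constant $O(L^2)$ for $a=0$ and $O(1)$ for $a=1$. Thus $S_a$ is $\frac12$-H\"older with constants of the same orders. Moreover $S_a$ is supported in $|\xi|\le2$, has bounded integral, and is at least $c$ for $|\xi|\le1/8$.

Fix a radial Schwartz function $q\ge0$ on $\R^d$, independent of $T$, which is positive on the closed unit ball and satisfies $\widehat q^{\,2}\le S_0,S_1$. A small multiple of the square of the Fourier transform of a nonnegative radial bump function supported in $|\xi|\le1/16$ will do. Define $r_a$ by $\widehat r_a=(S_a-\widehat q^{\,2})^{1/2}$, so that $\kappa_{aa}=q*q+r_a*r_a$.

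Let $0\le\omega\le1$ be smooth, radial, supported in the unit ball and equal to $1$ near $0$. Put $u^D=\omega(\cdot/D)\,u$. If $\widehat u$ is supported in $|\xi|\le2$ and is $\frac14$-H\"older with constant $H$, then convolving with the Fourier transform of $\omega(\cdot/D)$ gives
\begin{equation}\label{E: truncation}
|\widehat{u^D}-\widehat u|(\xi)\le C_pHD^{-1/4}(1+|\xi|)^{-p}\qquad\text{for all }p.
\end{equation}
This applies to $q$ and $r_1$ with $H=O(1)$, and to $r_0$ with $H=O(L)$.

For a white noise $W$ on $X$ and a radial $u$ write $u\star W(x)=\int u(|xy|)\,dW(y)$. Take independent white noises $W_0,W_0',W_1,W_1'$ and put
\[
G_a^D=q^D\star W_a+r_a^D\star W_a',\qquad G=G_0^D,\qquad h=G_1^{D_1},\qquad D_1=\Lambda^8,
\]
where $D\ge D_1$ is a large power of $\Lambda$. Balls of tame radius in $X$ are Euclidean up to negligible errors. So, by \eqref{E: truncation}, the derivatives of any fixed order of $G$, $G_1^D$ and $h$ have bounded variance, and those of $G_1^D-h$ have variance $O(\Lambda^{-4})$. The fields $G$ and $h$ are independent.

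\begin{proposition}\label{P: coupling}
For suitable $\ep$ and $D$, one can couple $f$ with the white noises so that with high probability
\[
\sup_X|f\circ e-G|=O(\delta/\Lambda),\qquad\sup_X|\partial_\nu f-h|=O(1/\Lambda).
\]
\end{proposition}

\begin{proof}
We use the following observation. Let $Y_1,Y_2$ be centred Gaussian vectors with covariance matrices $K_1,K_2$, and suppose that every row of $E=K_1-K_2$ has Euclidean norm at most $s^2$. Write $E=E_+-E_-$ for the positive and negative parts. Their diagonal entries satisfy
\[
(E_\pm)_{xx}\le\big((E^2)^{1/2}\big)_{xx}\le\big((E^2)_{xx}\big)^{1/2}\le s^2 .
\]
Let $Y_\pm$ be centred Gaussian vectors with covariances $E_\pm$, independent of $Y_1,Y_2$. Then $Y_1+Y_-$ and $Y_2+Y_+$ have the same law. So there is a coupling in which $Y_1-Y_2=Y_+-Y_-$.

The covariance of $G_a^D$ vanishes for $|xy|>2D$, and equals $(q^D*q^D+r_a^D*r_a^D)(|xy|)$ up to a negligible error. For a radial $u$ on $\R^d$, the Sobolev inequality gives $\|u(|xy|)\|_*\le C\|u\|_{H^d}$. Hence \eqref{E: truncation} shows that the covariance of $G_a^D$ is within $O(L^2D^{-1/4})$ of $\kappa_{aa}(|xy|)$ in the norm $\|\cdot\|_*$.

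Take a maximal $\delta\Lambda^{-2}$-separated subset of $X$. It has a tame number of points in each cell. Let $Y_1$ and $Y_2$ be the restrictions to it of $(F_0,F_1)$ and $(G,G_1^D)$. By Proposition \ref{P: flat} we can choose $\ep$ and $D$ so that the observation applies with $s=\delta\Lambda^{-2}$. Extend the coupling to $f$, $f^\flat$ and the white noises, using their conditional laws. With high probability all coordinates of $Y_1-Y_2$ are $O(\delta/\Lambda)$.

The following also hold with high probability, by \eqref{E: sup} and \eqref{E: filter}. The difference $f^\flat\circ e-F_0$ is $O(\delta/\Lambda)$ at the chosen points. The $C^3$ norm of $f-f^\flat$ is negligible, and that of $f^\flat$ is $O(\Lambda)$, whence $F_1-\partial_\nu f=O(\delta^2\Lambda)$. Also $G_1^D-h=O(1/\Lambda)$. This gives both estimates at the chosen points. They extend to $X$ because $f\circ e$, $\partial_\nu f$, $G$ and $h$ are all Lipschitz with constant $O(\Lambda)$.
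\end{proof}

Let $\alpha_1,\alpha_2\in H^j(X)$ be the pull-backs of the generator of $H^j(N)$ under the two projections. Say that an open subset of $X$ \emph{detects} $\alpha_i$ if it contains a cycle on which $\alpha_i$ is nonzero. This is equivalent to the restriction of $\alpha_i$ being nonzero. The set of $u\in C(X)$ for which $\{u>-\gamma\}$ detects $\alpha_i$ is open, and is preserved when $u$ increases.

\begin{proposition}\label{P: duality}
For every $\gamma>0$, the set $\{G>-\gamma\}$ detects $\alpha_1$ with probability at least $1-2^{-k}$.
\end{proposition}

\begin{proof}
Consider one copy of $N\times N$. It is covered by the open sets $\{G>-\gamma\}$ and $\{G<\gamma\}$. If $\alpha_1$ vanished on the first and $\alpha_2$ on the second, they would lift to relative classes whose product lies in $H^{2j}(N\times N,N\times N)=0$. But $\alpha_1\cup\alpha_2\ne0$. So the first set detects $\alpha_1$ or the second detects $\alpha_2$. The law of $G$ is invariant under $G\mapsto-G$ and under the exchange of the factors. Hence these two events have the same probability, which is at least $1/2$. The restrictions of $G$ to the $k$ copies are independent.
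\end{proof}

Moving the sheet will add a multiple of $h^2$ to $G$. Since $h^2$ has zeros it does not dominate a positive constant. The next two statements show that it does so in law. Put
\[
q_i(x)=\int_{Q_i}q^D(|xy|)\,dy\ge0 .
\]
There are constants $c_1,C_1$ such that for $x\in Q_i$ and all $l$,
\begin{equation}\label{E: q}
q_i(x)\ge c_1,\qquad q_l(x)\le C_1(1+|z_iz_l|)^{-d-1}.
\end{equation}

\begin{proposition}\label{P: minorant}
There are constants $p,C_2>0$ and random variables $Z_i$, determined by $h$, such that $|Z_i|\le1$, $\E Z_i\ge p/2$, and
\[
\sum_iZ_i\,q_i(x)\le C_2\,h(x)^2+O(1/D_1)\qquad\text{for all }x\in X.
\]
Each $Z_i$ is independent of the family $\{Z_l:|z_iz_l|>5D_1\}$.
\end{proposition}

\begin{proof}
Put $\Omega_{il}=(C_1/c_1)(1+|z_iz_l|)^{-d-1}$ if $R\le|z_iz_l|\le D_1$, and $\Omega_{il}=0$ otherwise. Fix the constant $R$ so that $\sum_l\Omega_{il}\le1/2$ for all $i$.

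Let $p_i$ be the probability that $h\ge1$ on the ball $B(z_i,R+1)$. We claim that $p_i\ge p$ for a constant $p>0$. Let $\zeta$ be $W_1(B(z_i,R+2))$, normalized to have variance $1$. Then $\E[\zeta h(x)]\ge c$ for $x\in B(z_i,R+1)$. The field $h-\zeta\,\E[\zeta h]$ is independent of $\zeta$, and the supremum of its absolute value on that ball has bounded mean. So it suffices that this supremum be at most twice its mean and that $\zeta$ exceed a large constant. This proves the claim.

Let $Y_i$ be $p/p_i$ times the indicator of the event that $h\ge1$ on $B(z_i,R+1)$, and put
\[
Z_i=Y_i-\sum_l\Omega_{il}Y_l .
\]
Since $0\le Y_i\le1$ and $\E Y_i=p$, we have $|Z_i|\le1$ and $\E Z_i\ge p/2$. Moreover $Z_i$ depends only on $W_1,W_1'$ in $B(z_i,2D_1+R+1)$. For $x\in Q_i$, \eqref{E: q} gives
\[
\sum_lZ_l\,q_l(x)\le\sum_lY_l\,q_l(x)-c_1\sum_l\Omega_{il}Y_l\le C_1\sum_{|z_iz_l|<R}Y_l+O(1/D_1).
\]
The last sum has a bounded number of terms, and it vanishes unless $h(x)\ge1$.
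\end{proof}

\begin{lemma}\label{L: absorb}
Let $\xi$ be a standard Gaussian vector in $\R^I$. Let $Z$ be a random vector independent of $\xi$, with $\E Z_i=0$ and $|Z_i|\le b$. Suppose that each $Z_i$ is independent of $(Z_l)_{l\notin I_i}$, where $|I_i|\le m$. Let $\Lambda\ge1$, $\vartheta=b\sqrt m\le1/\Lambda$ and $\gamma\ge Cb\vartheta\Lambda$, where $C$ is a large absolute constant. Then for every increasing Borel set $\mathcal A\subset\R^I$,
\[
\PP\big(\xi+Z+(\gamma,\dots,\gamma)\in\mathcal A\big)\ge\PP(\xi\in\mathcal A)-C|I|e^{-\Lambda^2/4}.
\]
\end{lemma}

\begin{proof}
Put $H(y)=\PP(\xi+y\in\mathcal A)$ and $H_i=\partial_iH\ge0$. Splitting $\xi$ into two independent halves, we can write $H_i(y)=\E\,\Phi_i(y+\xi/\sqrt2)$, where $\Phi_i(y)=\partial_i\PP(\xi/\sqrt2+y\in\mathcal A)$. Since $\mathcal A$ is increasing, $0\le\Phi_i\le1$. For $|v|\le\vartheta$,
\[
H_i(y+v)=\E\Big[\Phi_i(y+\xi/\sqrt2)\,e^{\sqrt2\langle\xi,v\rangle-|v|^2}\Big].
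\]
The exponential is $1+O(\vartheta\Lambda)$ when $|\langle\xi,v\rangle|\le\vartheta\Lambda$. By Cauchy--Schwarz the complementary event contributes $O(e^{-\Lambda^2/4})$. Hence
\begin{equation}\label{E: harnack}
|H_i(y+v)-H_i(y)|\le C\vartheta\Lambda\,H_i(y)+Ce^{-\Lambda^2/4}.
\end{equation}
For $0\le s\le1$ put $y_s=s(Z+(\gamma,\dots,\gamma))$. Let $y_s^i$ be the same vector with $Z_l$ replaced by $0$ for $l\in I_i$. Then $\E[Z_iH_i(y_s^i)]=0$ and $|y_s^i-y_s|\le\vartheta$. By \eqref{E: harnack},
\[
\frac{d}{ds}\E H(y_s)=\sum_i\E\big[(Z_i+\gamma)H_i(y_s)\big]\ge\sum_i\Big((\gamma-Cb\vartheta\Lambda)\,\E H_i(y_s)-Cb\,e^{-\Lambda^2/4}\Big).
\]
Integrating in $s$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T: main}}

We start with part (1). Use the coupling of Proposition \ref{P: coupling} and define
\[
\widetilde e:X\to U,\qquad\widetilde e(x)=x^{\delta h(x)}.
\]
With high probability $h$ and $\nabla^2f$ are $O(\Lambda)$. In that case $\widetilde e$ does take values in $U$, and is homotopic there to $e$. Taylor's formula and the inequality $h\,\partial_\nu f\ge\frac12h^2-\frac12(\partial_\nu f-h)^2$ give, with high probability and uniformly on $X$,
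\[
f\circ\widetilde e\ \ge\ f\circ e+\delta h\,\partial_\nu f-C\delta^2\Lambda^3\ \ge\ G+\tfrac12\delta h^2-o(\delta).
\]
Put $c_2=1/(2C_2)$ and
\[
\widetilde G=G+c_2\delta\sum_i\big(Z_i-\E Z_i+p/4\big)q_i,\qquad\gamma=c_1c_2p\,\delta/8 .
\]
We have $\E Z_i\ge p/2$ and $\sum_iq_i\ge c_1$. So Proposition \ref{P: minorant} gives, with high probability,
\begin{equation}\label{E: domination}
f\circ\widetilde e\ \ge\ \widetilde G+2\gamma-o(\delta)\ \ge\ \widetilde G+\gamma\qquad\text{on }X.
\end{equation}

Next we compare $\widetilde G$ with $G$. The variables $\xi_i=v_i^{-1/2}W_0(Q_i)$ are independent standard Gaussians, and
\[
G=\sum_i\xi_i\,v_i^{-1/2}q_i+G',
\]
where $\xi$, $G'$ and $h$ are independent. Given $G'$, the event that $\{G>-\gamma\}$ detects $\alpha_1$ is increasing in $\xi$. One passes from $G$ to $\widetilde G$ by adding $c_2\delta v_i^{1/2}(Z_i-\E Z_i+p/4)$ to $\xi_i$. Apply Lemma \ref{L: absorb} to the centred part of this vector, with $|I|=O(T^d)$, $b=O(\delta)$ and $m=O(\Lambda^{8d})$. Then $\vartheta\Lambda=O(\delta\Lambda^{4d+1})=o(1)$. So the lemma requires a shift $o(\delta)$, and a shift $c\delta$ is available. Together with Proposition \ref{P: duality} this shows that
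\[
\PP\big(\{\widetilde G>-\gamma\}\text{ detects }\alpha_1\big)\ge1-2^{-k}-o(1).
\]

Let $\alpha$ generate $H^j(U)\cong\Z/2$. Since $\widetilde e$ is homotopic to $e_0$, we have $\widetilde e^{\,*}\alpha=\alpha_1$. By \eqref{E: domination}, $\widetilde e$ maps $\{\widetilde G>-\gamma\}$ into $\{f>0\}\cap U$. It therefore maps a cycle on which $\alpha_1$ is nonzero to a cycle in $\{f>0\}\cap U$ homologous to $N$. As $k$ is arbitrary, $\{f>0\}$ shadows $N$ with high probability. By symmetry, so does $\{f<0\}$.

The manifolds $U_\pm=U\cap\{\pm f\ge0\}$ have common boundary $U\cap V(f)$, and the Mayer--Vietoris sequence
\[
H_j(U\cap V(f))\to H_j(U_+)\oplus H_j(U_-)\to H_j(U)
\]
is exact. We have found classes in $H_j(U_+)$ and $H_j(U_-)$ which both map to $[N]$. They come from one class in $H_j(U\cap V(f))$, and this class maps to $[N]$. This proves part (1).

For part (2) put $i=n-j<n/2$. Extend the disc bundle slightly and trivialize it over a small ball in $N$. This gives a chart $B^j\times B^i(3)$ in which $U$ is $B^j\times B^i(1)$. Let $I\subset B^j$ be a segment with ends $y,y'$, and let $S$ be the smoothed boundary of $I\times B^i(2)$. Then $S$ is an $i$-sphere with trivial normal bundle, so it is foldable. It meets $U$ in the two fibres over $y$ and $y'$. Let $U'$ be a tubular neighbourhood of $S$, so thin that $U'\cap U$ lies over disjoint small balls about $y$ and $y'$.

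By part (1), with high probability $\{f<0\}\cap U'$ contains a cycle homologous to $S$ in $U'$. Consider the part of this cycle which lies in $U$ over the ball about $y$. It is a locally finite cycle of $U$, homologous as such to the fibre over $y$. So it has intersection number $1$ with every cycle homologous to $N$ in $U$. Hence no such cycle is contained in $\{f\ge0\}$. \qed

\subsection{Proof of Corollaries \ref{C: Lefschetz} and \ref{C: giant}}

Apply Theorem \ref{T: main} to finitely many foldable submanifolds which span $H_j(M)$. With high probability every class of $H_j(M)$ is represented both in $V(f)$ and in $\{f>0\}$. The first fact is the surjectivity. The second shows that each $(n-j)$-cycle in $V(f)$ has zero intersection number with all of $H_j(M)$. So it is null-homologous in $M$, by Poincar\'e duality.

By Thom's theorem \cite{Th}, every class in $H_j(M)$ is represented by a map from a closed manifold. For $2j<n$ this map can be taken to be an embedding. If $j<n/4$ all its components are foldable. The homology of a product of spheres is spanned by subproducts, which have trivial normal bundle and embed as hypersurfaces in Euclidean space. The normal bundle of a circle has two independent sections if $M$ is orientable or $n\ge4$. This proves Corollary \ref{C: Lefschetz}.

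For Corollary \ref{C: giant}, return to the original metric. Let $N$ be a contractible embedded circle passing within $\rho/2$ of every point, and let $U$ have fibres of diameter less than $\rho/2$. With high probability some component of $V(f)\cap U$ shadows $N$. Such a component meets every fibre of $U$. \qed

\subsection{Proof of Theorem \ref{T: sphere}}

As above, part (2) follows from part (1) in dimension $n-j$. So let $N$ be foldable, with $d=2j\le n-2$. On the sphere, a small isotopy makes $N$ disjoint from $-N$, since $2j<n$. Shrinking $U$, we may assume that $\overline U\cap(-\overline U)=\emptyset$.

Normalize $f$ to have variance $1$, and take $f^\flat=f$ and $\kappa=B$. The derivatives of $f$ have bounded variance in the rescaled metric. On $\R^n$ we have $K(x,y)=B(|xy|)$. On $S^n$, Laplace's integral expresses $K(x,y)$ as the mean of $(\cos\theta+i\omega_1\sin\theta)^T$ over $\omega\in S^{n-1}$, where $\theta=|xy|/T$. So $K(x,y)-B(|xy|)$ is negligible when $|xy|$ is tame. In both cases
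\[
|K(x,y)|\le C(1+|xy|)^{-(n-1)/2}\qquad(x,y\in U);
\]
for the sphere see \cite[Theorem 7.32.2]{Sz}.

These facts replace Proposition \ref{P: covariance} everywhere except in \eqref{E: far}. In its place we use
\[
|\E F_a(x)F_b(y)|\le C\delta^{-2}\min(\rho,T)^{-(n-1)/2},
\]
which follows from part (d) of Proposition \ref{P: fold}. Since $d\le n-2$, the range $\rho>D_0$ now contributes $O(\delta^{-2}D_0^{-1/2})$ to the norm. So Proposition \ref{P: flat} holds, and the rest of the proof is unchanged. \qed

\medskip

Several parts of the argument have antecedents. The use of duality and symmetry in the middle dimension is due to Duncan, Kahle and Schweinhart \cite{DKS} on the torus, and Proposition \ref{P: duality} is a version of it based on the Lusternik--Schnirelmann lemma. Parallel slices are used in \cite{DRRV}, where the main difficulty is to join the paths found in different slices. No such joining is available for cycles of higher dimension, and the corrugated sheet is what allows us to avoid it. That an extra dimension is worth a change of parameter is the principle of Aizenman and Grimmett \cite{AG}. Their proof modifies the configuration near a pivotal point, which is not possible for a band limited field. Its role is taken by Proposition \ref{P: minorant}, which imitates a Selberg minorant, and by Lemma \ref{L: absorb}, an interpolation in the spirit of \cite{Se}. The truncated white noise representation is as in \cite{MV}.

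\end{document}
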